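\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\KB}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dv}{\,dv}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tS}{\widetilde\Sigma}

\title[Higher eigenvalues and the Klein bottle]
{Sharp harmonic-mean inequalities for higher eigenvalues and the Klein bottle}
\author{Claude}
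\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50; Secondary 35P15, 53C28, 55Q45, 81Q10}
\keywords{Isoperimetric inequalities, Reciprocal sums, Klein bottle, Magnetic Laplacian, Hopf map}

\begin{document}

\begin{abstract}
We determine the suprema of the second and third positive Laplace eigenvalues of the Klein bottle at unit area. They equal $24\pi$ and $32\pi$, and no smooth metric attains them. Both values come from one inequality, valid on every compact surface: for $k\leq3$, the harmonic mean of three consecutive positive eigenvalues, starting with the $k$th, is at most $8\pi k+4\pi(2-\chi)$ divided by the area. The constant is sharp on every connected sum of at most $k$ projective planes. The trial functions are quadratic expressions in magnetic ground states. Their orthogonality to the lower eigenfunctions comes from the nontriviality of the square of the quaternionic Hopf map. The same argument bounds each of the first four Neumann eigenvalues of a compact manifold by four times the corresponding eigenvalue for an arbitrary magnetic potential. For all indices we obtain averaged inequalities and an explicit bound linear in $k$ and $\chi$.
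\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The theory of extremal eigenvalues on surfaces grew out of two inequalities for reciprocal sums. Szeg\H{o} \cite{Szego} proved that the disk maximizes the harmonic mean of the first two positive Neumann eigenvalues among simply connected planar domains of given area. Hersch \cite{Hersch} proved that every metric on the two-sphere satisfies
\[
 \frac1{\mu_2}+\frac1{\mu_3}+\frac1{\mu_4}\geq\frac{3\operatorname{Area}}{8\pi}.
\]
Chen--Yang \cite{ChenYang} recently carried Szeg\H{o}'s inequality over to simply connected spherical domains and to Aharonov--Bohm operators. They build on work of Provenzano--Savo \cite{PS} and Michetti--Provenzano--Savo \cite{MPS}, and their Neumann trial functions are obtained from magnetic ones by a change of gauge.

These results concern the bottom of the spectrum of a simply connected surface. Our aim is to obtain sharp inequalities when the index is higher and the topology is nontrivial.

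Throughout, manifolds are compact and connected unless stated otherwise. We write
\[
 0=\mu_1(M)<\mu_2(M)\leq\mu_3(M)\leq\cdots
\]
for the Laplace eigenvalues, with the Neumann condition if $\partial M\neq\varnothing$, and $|M|$ for the volume. We shall use the harmonic means
\[
 H_k(M)=\frac{3}{\mu_{k+1}(M)^{-1}+\mu_{k+2}(M)^{-1}+\mu_{k+3}(M)^{-1}}\geq\mu_{k+1}(M).
\]
For a closed surface $\Sigma$, the basic problem is to find
\[
 \Lambda_k(\Sigma)=\sup_g\ \mu_{k+1}(\Sigma,g)\,|\Sigma|_g .
\]
It has been solved for all $k$ on the sphere and the projective plane, where $\Lambda_k=8\pi k$ \cite{KNPP} and $\Lambda_k=8\pi k+4\pi$ \cite{LiYau,Karpukhin21}, respectively. When $\chi(\Sigma)\leq0$, the value $\Lambda_1$ is known for the torus \cite{Nad96}, the Klein bottle \cite{JNP,EGJ,CKM}, and the orientable surface of genus two \cite{NS}. The only higher value known to us in this range is $\Lambda_2(\mathbb T^2)=8\pi^2/\sqrt3+8\pi$, obtained very recently by Pigazzini \cite{Pigazzini}.

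\subsection{Main results}

For a compact surface $\Omega$, orientable or not, let $\Sigma$ be the closed surface obtained by attaching a disk to each boundary circle, and put $\chi=\chi(\Sigma)$. Thus $\Sigma=\Omega$ when $\Omega$ is closed. Let $N_m$ be the connected sum of $m$ projective planes, with $N_0=\Sph^2$. Then $\chi(N_m)=2-m$, and $N_2$ is the Klein bottle $\KB$.

\begin{theorem}\label{thm:A}
Let $\Omega$ be a compact Riemannian surface, possibly with smooth boundary, and let $k\in\{1,2,3\}$. Then
\begin{equation}\label{eq:main}
 H_k(\Omega)\,|\Omega|\leq8\pi k+4\pi(2-\chi).
\end{equation}
The inequality is strict if $\chi\leq0$ or $\partial\Omega\neq\varnothing$.
\end{theorem}

For $k=1$ and orientable $\Sigma$ this is the inequality of Hersch and Yang--Yau \cite{YangYau}. Its main interest lies in the nonorientable case, where it is sharp.

\begin{theorem}\label{thm:B}
If $k\in\{1,2,3\}$ and $0\leq m\leq k$, then $\Lambda_k(N_m)=8\pi k+4\pi m$. In particular,
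\[
 \Lambda_2(\KB)=24\pi,\qquad \Lambda_3(\KB)=32\pi,\qquad \Lambda_3(N_3)=36\pi,
\]
and none of these three values is attained by a smooth metric.
\end{theorem}

The suprema are approached by metrics that split into $m$ round projective planes and $k-m$ round spheres. Each previously known higher value equals $\Lambda_1+8\pi(k-1)$ and is approached by attaching spheres to a maximizer of the first eigenvalue. The Klein bottle does not follow this rule, since $\Lambda_1(\KB)\approx13.365\pi$.

The key step is to make a trial map orthogonal to several eigenfunctions at once. This rests on the following statement of Borsuk--Ulam type. Let $\HH$ denote the quaternions, let
\[
 V_2(\HH^n)=\{Z\in\HH^{n\times2}:Z^*Z=I\},
\]
and let $\cE\cong\R^5$ be the space of traceless Hermitian $2\times2$ matrices over $\HH$. An element $u\in\Sp(2)$ acts on these spaces by $Z\mapsto Zu$ and $X\mapsto u^*Xu$.

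\begin{theorem}[Equivariant zeros]\label{thm:zero}
For $n\in\{2,3,4\}$, every continuous $\Sp(2)$-equivariant map $V_2(\HH^n)\to\cE^{n-2}$ has a zero.
\end{theorem}

We next compare the Neumann and magnetic spectra directly. Let $A$ be a unitary connection on a Hermitian line bundle over $M$, and let
\[
 0\leq\lambda_1(M,A)\leq\lambda_2(M,A)\leq\cdots
\]
be the magnetic Neumann eigenvalues. On a surface we also allow Aharonov--Bohm potentials with finitely many poles, in the finite-energy realization used in \cite{ChenYang}. The diamagnetic inequality $\mu_1\leq\lambda_1$ does not extend to higher eigenvalues, but it does so up to a universal factor.

\begin{theorem}\label{thm:C}
Let $M$ be a compact Riemannian manifold of any dimension, possibly with smooth boundary, and let $A$ be as above.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item For $n\in\{2,3,4\}$ one has $\mu_n(M)\leq4\lambda_n(M,A)$, and the constant is sharp.
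\item If $A$ is a closed one-form with all periods in $\pi\mathbb Z$, the same inequality holds for every $n$.
\item For every $A$ and all $n,k\geq1$,
\[
 \sum_{j=1}^n\mu_j(M)\leq2\sum_{j=1}^n\lambda_j(M,A),
 \qquad
 \mu_{k+1}(M)\leq4\lambda_{2k}(M,A).
\]
\end{enumerate}
\end{theorem}

The argument for (iii) gives isoperimetric bounds with no restriction on the index.

\begin{theorem}\label{thm:D}
Let $\Omega$ be as in Theorem~\ref{thm:A}. For every $k\geq1$,
\begin{equation}\label{eq:sum}
 |\Omega|\sum_{j=1}^{k}\mu_{j+1}(\Omega)\leq4\pi k(k+1)+2\pi(k+1)(2-\chi)
\end{equation}
and
\begin{equation}\label{eq:linear}
 \mu_{k+1}(\Omega)\,|\Omega|\leq16\pi k-4\pi\chi .
\end{equation}
\end{theorem}

\begin{remark}
We expect that $\Lambda_k(\Sigma)\leq8\pi k+4\pi(2-\chi)$ for every $k$. This would give $\Lambda_k(\KB)=8\pi(k+1)$ for all $k\geq2$. We do not prove it for $k\geq4$. Inequality \eqref{eq:sum} shows that it holds on average for each metric, since the right-hand side of \eqref{eq:sum} is at most $\sum_{j=1}^k(8\pi j+4\pi(2-\chi))$.
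\end{remark}

\subsection{Method and relation to previous work}

A gauge transformation turns a magnetic state into a function only when the field vanishes and the fluxes are integral. A Hermitian product of two states is a function for every field. We take two sections of a quaternionic line bundle and compose them with the Hopf map $\HH^2\to\R^5$. For magnetic ground states on a surface, the normalized map to $\Sph^4$ has energy bounded by the degree of the bundle. The Riemann--Roch theorem supplies a $(k+1)$-dimensional space of such states. We use the choice of a plane in this space, and of a basis of that plane, to remove the first $k$ eigenfunctions. For $k=3$ this works because the square of the Hopf element $\nu\in\pi_3^s$ is nonzero.

Centering by a conformal group and the reciprocal variational principle are due to Szeg\H{o} and Hersch. Holomorphic trial maps go back to Yang--Yau \cite{YangYau} and Bourguignon--Li--Yau \cite{BLY}. Our maps to $\Sph^4$ are twistor projections, as studied by Bryant \cite{Bryant}, and the bundles in Lemma~\ref{lem:bundle} are the quaternionic line bundles of real algebraic geometry \cite{GrossHarris}. Topological arguments for the second eigenvalue, based on folding, begin with Nadirashvili \cite{Nad02}; see also \cite{KS,Pigazzini}, and \cite{Eddaoudi} for reciprocal sums on spheres and orientable surfaces. The results of \cite{KNPP,Karpukhin21} use the existence theory of maximal metrics and the structure of harmonic two-spheres. Our proof uses neither folding nor maximal metrics.

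Bounds linear in $k$ are due to Korevaar \cite{Korevaar}. Hassannezhad \cite{Hass} made them additive in $k$ and the genus, with large constants. The explicit bounds of \cite{KNPPsurvey} are multiplicative in $k$ and the genus; on $\KB$ they give $\Lambda_k\leq32\pi k$. The proof of Theorem~\ref{thm:C}(iii) uses Berezin's covariant symbols \cite{Berezin}. Other comparisons of magnetic and nonmagnetic eigenvalues, based on semigroup domination, are discussed in \cite{Frank}.

Section~\ref{sec:prelim} constructs the trial maps. Section~\ref{sec:main} proves Theorem~\ref{thm:A}, and Section~\ref{sec:magnetic} proves Theorems~\ref{thm:C} and~\ref{thm:D}. The appendix contains the proofs of Theorem~\ref{thm:zero} and of the sharpness statement, Theorem~\ref{thm:B}.

\section{Magnetic preliminaries and Hopf trial maps}\label{sec:prelim}

We use the nonnegative Laplacian $\Delta$. We fix real orthonormal eigenfunctions $\varphi_j$ associated with $\mu_j$, so that $\varphi_1$ is constant.

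\subsection{Quaternionic line bundles}

A quaternionic line bundle $\cL\to M$ is a bundle of one-dimensional right $\HH$-vector spaces with a Hermitian metric. Connections $\nabla$ are assumed to be metric and $\HH$-linear. In a local unit frame $e$,
\[
 s=eq,\qquad \nabla s=e(dq+\mathfrak aq),
\]
where $\mathfrak a$ is a one-form with values in $\operatorname{Im}\HH$. The Neumann eigenspaces of $\nabla^*\nabla$ are right $\HH$-vector spaces. We write $\lambda_j(M,\nabla)$ for the eigenvalues, counted with multiplicity over $\HH$. A complex line bundle $L$ with connection $A$ gives $\cL=L\otimes_\C\HH$, and then $\lambda_j(M,\nabla)=\lambda_j(M,A)$.

\subsection{Quadratic trial maps}

Let $s=(s_1,\dots,s_r)$ be a row of sections, written locally as $s=eq$ with $q\in\HH^{1\times r}$. A change of frame multiplies $q$ on the left by a unit quaternion. Hence the Hermitian matrix $s^*s:=q^*q$ and the norm $|s|:=|q|$ are globally defined. Matrices carry the inner product $\operatorname{Re}\tr(X^*Y)$. For $r=2$ put
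\[
 h(s)=s^*s-\tfrac12|s|^2I\in\cE,
 \qquad\text{so that}\qquad
 |h(s)|^2=\tfrac12|s|^4,\quad h(su)=u^*h(s)u\quad(u\in\Sp(2)).
\]
The restriction of $\sqrt2\,h$ to the unit sphere of $\HH^2$ is the Hopf fibration $\Sph^7\to\Sph^4$.

Where $s\neq0$, let $\nabla^\perp s$ be the component of $dq+\mathfrak aq$ orthogonal to the line $\HH q$.

\begin{lemma}\label{lem:pointwise}
Where $s\neq0$,
\begin{equation}\label{eq:dF}
 \Bigl|d\frac{s^*s}{|s|^2}\Bigr|^2=\frac{2|\nabla^\perp s|^2}{|s|^2},
 \qquad
 \Bigl|d\frac{s^*s}{|s|}\Bigr|^2\leq2|\nabla s|^2 .
\end{equation}
If $s,\nabla s\in L^2$, then $s^*s/|s|$, extended by zero, belongs to $H^1(M)$ and satisfies the second estimate almost everywhere.
\end{lemma}

\begin{proof}
Write $q=\rho w$ with $|w|=1$, and $dw=aw+v$ with $a\in\operatorname{Im}\HH$ and $vw^*=0$. Then $\nabla^\perp s=\rho v$ and
\[
 d(w^*w)=v^*w+w^*v.
\]
The matrices $v^*w$, $w^*v$ and $w^*w$ are mutually orthogonal, with norms $|v|$, $|v|$ and $1$. This gives the first identity, and also
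\[
 |d(\rho\,w^*w)|^2=|d\rho|^2+2\rho^2|v|^2\leq2|\nabla s|^2 .
\]
The map $q\mapsto q^*q/|q|$ is Lipschitz, and smooth away from $0$, so the last assertion follows from the chain rule. Finitely many poles on a surface are removable for $H^1$ functions.
\end{proof}

\subsection{Ground states on the orientation cover}\label{sec:cover}

Let $\Sigma$ be a closed Riemannian surface with Euler characteristic $\chi$. Its orientation cover $\tS$ is a Riemann surface, with two components when $\Sigma$ is orientable. The deck transformation $\iota$ is antiholomorphic.

\begin{lemma}\label{lem:bundle}
Let $D\equiv\chi\pmod2$ be an integer, and let $B\in C^\infty(\Sigma)$ satisfy $\int_\Sigma B\dv=\pi D$. Then there exist a Hermitian line bundle $L\to\tS$ of degree $D$, a unitary connection on $L$ with magnetic field $B$, and a parallel antilinear isometry $J:L\to L$ that covers $\iota$ and satisfies $J^2=-1$.

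If $\chi\leq0$, there are two such bundles whose holomorphic structures $\nabla^{0,1}$ are not isomorphic.
\end{lemma}

\begin{proof}
Immerse $\Sigma$ in $\R^3=\operatorname{Im}\HH$. The Gauss map $N:\tS\to\Sph^2$ satisfies $N\circ\iota=-N$ and has degree $\chi(\tS)/2=\chi$. Modify $N$ in a small disk $U$, and in $\iota U$ so as to preserve this symmetry. Both $\iota$ and the antipodal map reverse orientation, so the two modifications contribute equally to the degree. In this way the degree can be changed by any even integer. Put
\[
 L_x=\{q\in\HH:N(x)q=qi\},
\]
with complex structure given by right multiplication by $i$. This is the pullback of a Hopf bundle, so we may choose $N$ to make $\deg L=D$. Right multiplication by $j$ maps $L_x$ to $L_{\iota x}$ and defines $J$. It is parallel for the connection induced from the trivial bundle $\HH$.

The magnetic field $B_0$ of this connection is $\iota$-invariant and satisfies $\int_\Sigma B_0\dv=\pi D$. Adding $i\alpha$ to the connection keeps $J$ parallel whenever $\alpha$ is a real one-form with $\iota^*\alpha=-\alpha$. We obtain the field $B$ by taking $\alpha=\pm{*d\phi}$, where $\Delta\phi=B-B_0$ on $\Sigma$.

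If $\chi\leq0$, then $\tS$ carries a nonzero harmonic one-form. Since $*$ anticommutes with $\iota^*$, there is one with $\iota^*\alpha=-\alpha$. Adding $it\alpha$, with $t\neq0$ small, leaves the field unchanged and tensors $L$ with a flat unitary bundle of nontrivial holonomy. Such a bundle is holomorphically nontrivial.
\end{proof}

The fibers $L_x\oplus L_{\iota x}$ form a quaternionic line bundle $\cL\to\Sigma$, on which $j$ acts by $J$. Sections of $\cL$ over $\Sigma$ are the same as sections of $L$ over $\tS$. The map $J$ preserves holomorphic sections, so $H^0(L)$ is a right $\HH$-vector space. By the Riemann--Roch theorem, $\dim_\C H^0(L)\geq D+\chi$. Thus
\begin{equation}\label{eq:RR}
 \dim_\HH H^0(L)\geq n\qquad\text{when}\qquad D=2n-\chi .
\end{equation}
The Bochner--Kodaira identity gives
\begin{equation}\label{eq:Bochner}
 \int_\Sigma|\nabla s|^2\dv=\int_\Sigma B|s|^2\dv,\qquad s\in H^0(L).
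\end{equation}

Let $s=(s_1,\dots,s_r)$ be a nonzero row in $H^0(L)$. On $\tS$, the function $|s|$ is the norm of the holomorphic section
\[
 \sigma=(s_1,Js_1,\dots,s_r,Js_r)
\]
of $L\otimes\C^{2r}$. By the Poincar\'e--Lelong formula,
\begin{equation}\label{eq:PL}
 \omega_s:=B\dv-\Delta\log|s|
\end{equation}
is a nonnegative measure on $\Sigma$ of mass $\pi D$. It has an atom at each zero of $s$. Elsewhere it is the pullback of the Fubini--Study form by the curve $[\sigma]$, and its density is $|\sigma|^{-2}$ times the squared norm of the component of $\nabla\sigma$ orthogonal to $\C\sigma$.

Green's representation formula and \eqref{eq:PL} show that $\log|s|$ minus its mean is bounded above, and bounded in $L^1$, independently of $s$. Consequently,
\begin{equation}\label{eq:log}
 \int_\Sigma\bigl|\log|s|\bigr|\dv\quad\text{is bounded on the unit sphere of }H^0(L).
\end{equation}

\begin{lemma}\label{lem:energy}
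Let $s_1,s_2\in H^0(L)$ be linearly independent over $\HH$. Put $s=(s_1,s_2)$ and
\[
 f=\frac{\sqrt2\,h(s)}{|s|^2}:\Sigma\to\Sph^4\subset\cE .
\]
Then, for every unit vector $X\in\cE$,
\begin{equation}\label{eq:energy}
 \int_\Sigma|df|^2\dv\leq4\pi D,
 \qquad
 \int_\Sigma|d\langle f,X\rangle|^2\dv\leq\frac{4\pi D}3 .
\end{equation}
If the first inequality is an equality, then $s$ has no zeros, $|df|^2\dv=4\omega_s$, and $f$ is a harmonic map.
\end{lemma}

\begin{proof}
As a frame $e$ of $\cL$, take a unit section of $L$ over one sheet of $\tS$. If $s_a=\sigma_ae$ and $Js_a=\sigma_a'e$ on that sheet, then $q_a=\sigma_a-\sigma_a'j$. This identifies $\C^4$ isometrically with $\HH^2$, and the line $\C\sigma$ with $\C q\subset\HH q$. Hence $f$ is the composition of the holomorphic curve $[\sigma]:\tS\to\mathbb{CP}^3$ with the twistor fibration $\mathbb{CP}^3\to\Sph^4$. In particular, $f$ extends across the zeros of $s$ and is real analytic in conformal coordinates.

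By \eqref{eq:dF} and the inclusion $\C q\subset\HH q$,
\[
 |df|^2\dv=\frac{4|\nabla^\perp s|^2}{|s|^2}\dv\leq4\omega_s .
\]
This proves the first inequality. In the case of equality, $\omega_s$ has no atoms and $[\sigma]$ is orthogonal to the twistor fibers. The projection of such a horizontal holomorphic curve is harmonic \cite{Bryant}.

The group $\Sp(2)$ is transitive on the unit sphere of $\cE$. After a unitary change of the pair we may therefore assume that
\[
 \langle f,X\rangle=\frac{|s_1|^2-|s_2|^2}{|s_1|^2+|s_2|^2}=\tanh\psi,
 \qquad \psi=\log|s_1|-\log|s_2|.
\]
The function $\psi$ is smooth apart from finitely many logarithmic poles, and $\Delta\psi=\omega_{s_2}-\omega_{s_1}$. For a regular value $t$, the divergence theorem gives
\[
 \int_{\{\psi=t\}}|d\psi|\,d\ell=(\omega_{s_2}-\omega_{s_1})(\{\psi>t\})\leq\pi D .
\]
By the coarea formula,
\[
 \int_\Sigma|d\tanh\psi|^2\dv\leq\pi D\int_{-\infty}^\infty\frac{dt}{\cosh^4t}=\frac{4\pi D}3 .\qedhere
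\]
\end{proof}

\subsection{Centering and orthogonality}

We return to a general compact manifold $M$. The next proposition will be used with $p=0$ for Theorem~\ref{thm:A} and with $p=1$ for Theorem~\ref{thm:C}.

\begin{proposition}\label{prop:orth}
Let $W$ be a right $\HH$-vector space of $L^2$ sections of $\cL$, of dimension $n\in\{2,3,4\}$, and let $p\in\{0,1\}$. If $p=0$, assume that $\int_M|\log|s||\dv$ is bounded on the unit sphere of $W$. Then there is an $\HH$-independent pair $s\in W^2$ such that
\begin{equation}\label{eq:orth}
 \int_M|s|^{p-2}h(s)\,\varphi_j\dv=0,\qquad j=1,\dots,n-1 .
\end{equation}
\end{proposition}

\begin{proof}
We first center each plane in $W$. Let $\cP$ be the set of positive Hermitian $2\times2$ matrices over $\HH$ whose eigenvalues have product one. It is the hyperboloid model of hyperbolic $5$-space. Its geodesics are
\[
 t\longmapsto g\operatorname{diag}(e^t,e^{-t})g^*,\qquad g\in\mathrm{SL}_2(\HH).
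\]
Fix an orthonormal basis $(w_1,\dots,w_n)$ of $W$. For $Z\in V_2(\HH^n)$ put $s_Z=(w_1,\dots,w_n)Z$ and
\[
 \Psi_Z(P)=\int_M\ell_p\bigl(|s_ZP^{1/2}|\bigr)\dv,
 \qquad \ell_0(x)=\log x,\quad \ell_1(x)=x .
\]
Note that $|s_Zg|$ depends only on $gg^*$. Along the geodesic above, the integrand is therefore
\[
 \ell_p\Bigl(\sqrt{e^t|s_1'|^2+e^{-t}|s_2'|^2}\Bigr),\qquad (s_1',s_2')=s_Zg .
\]
This is convex in $t$. If $p=1$, it is strictly convex wherever $s_Z\neq0$. If $p=0$, it is strictly convex wherever $s_1'$ and $s_2'$ are both nonzero, which holds almost everywhere by the hypothesis. Hence $\Psi_Z$ is strictly convex along geodesics.

Every $P\in\cP$ lies on such a geodesic with $g\in\Sp(2)$ and $t\geq0$. Then $s_1'$ is a unit vector of $W$, and
\[
 \Psi_Z(P)\geq\int_M\ell_p\bigl(e^{t/2}|s_1'|\bigr)\dv .
\]
The right-hand side tends to infinity with $t$, uniformly in $Z$ and $g$, whereas $\Psi_Z(I)$ is bounded above. Thus $\Psi_Z$ has a unique minimizer $P(Z)$, and these minimizers lie in a fixed compact set.

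Put $\hat s_Z=s_ZP(Z)^{1/2}$. Differentiating along $P^{1/2}e^{tX}P^{1/2}$, with $X\in\cE$, shows that the minimizer is characterized by
\begin{equation}\label{eq:centered}
 \int_M|\hat s_Z|^{p-2}h(\hat s_Z)\dv=0 .
\end{equation}
This equation passes to limits by dominated convergence, so $P(Z)$ is continuous. Uniqueness also gives $P(Zu)=u^*P(Z)u$, and hence $\hat s_{Zu}=\hat s_Zu$, for $u\in\Sp(2)$.

It follows that the map
\[
 V_2(\HH^n)\to\cE^{n-2},\qquad
 Z\longmapsto\Bigl(\int_M|\hat s_Z|^{p-2}h(\hat s_Z)\,\varphi_j\dv\Bigr)_{j=2}^{n-1},
\]
is continuous and equivariant. By Theorem~\ref{thm:zero} it vanishes at some $Z$. Together with \eqref{eq:centered}, this gives \eqref{eq:orth} for $s=\hat s_Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:main}

Extend the metric of $\Omega$ smoothly to $\Sigma$. In this section
\[
 n=k+1,\qquad D=2n-\chi,\qquad E=4\pi D=8\pi k+4\pi(2-\chi),
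\]
and $\mu_j$, $\varphi_j$ refer to $\Omega$.

\subsection{The five real trial functions}

Take any bundle $L$ of degree $D$ from Lemma~\ref{lem:bundle}. Restriction to $\Omega$ is injective on $H^0(L)$, by the identity theorem. By \eqref{eq:RR} and \eqref{eq:log}, Proposition~\ref{prop:orth} applies on $\Omega$ with $p=0$. It yields a map $f:\Sigma\to\Sph^4$ as in Lemma~\ref{lem:energy} such that
\[
 \int_\Omega f\varphi_j\dv=0,\qquad j=1,\dots,k .
\]
Choose an orthonormal basis $X_1,\dots,X_5$ of $\cE$ such that $X_a$ is orthogonal to the vectors $\int_\Omega f\varphi_{k+i}\dv$ for $1\leq i<a$. Put
\[
 f_a=\langle f,X_a\rangle,\qquad E_a=\int_\Omega|df_a|^2\dv,\qquad \tau_a=\frac1{\mu_{k+a}} .
\]
Then $f_a$ is orthogonal to $\varphi_1,\dots,\varphi_{k+a-1}$, so
\begin{equation}\label{eq:Rayleigh}
 \int_\Omega f_a^2\dv\leq\tau_aE_a .
\end{equation}
By Lemma~\ref{lem:energy}, $E_a\leq E/3$ and $\sum_aE_a\leq E$. Since $\sum_af_a^2=1$ and $\tau_1\geq\dots\geq\tau_5$,
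\begin{equation}\label{eq:chain}
 |\Omega|\leq\sum_{a=1}^5\tau_aE_a
 \leq\sum_{a=1}^2(\tau_a-\tau_3)E_a+\tau_3\sum_{a=1}^5E_a
 \leq\frac E3(\tau_1+\tau_2+\tau_3).
\end{equation}
This is \eqref{eq:main}.

\subsection{Strictness}

Suppose that equality holds in \eqref{eq:main}. Then \eqref{eq:chain} forces $\sum_aE_a=E$ and equality in \eqref{eq:Rayleigh} for every $a$.

The map $f$ is real analytic. It is nonconstant because it has mean zero on $\Omega$. If $\partial\Omega\neq\varnothing$, it therefore has positive energy on $\Sigma\setminus\Omega$. Then $\sum_aE_a<E$, a contradiction.

Now let $\Omega=\Sigma$ and $\chi\leq0$. By Lemma~\ref{lem:energy}, the pair $s$ has no zeros and $f$ is harmonic, that is, $\Delta f=|df|^2f$. Equality in \eqref{eq:Rayleigh} makes each nonzero $f_a$ an eigenfunction. Hence $|df|^2$ is constant, and
\[
 \omega_s=\frac{\pi D}{|\Sigma|}\dv .
\]
Thus $[\sigma]:\tS\to\mathbb{CP}^3$ pulls back $\mathcal O(1)$ to $L$, and it pulls back the Fubini--Study metric to a constant multiple of the given metric. The constant does not depend on $L$.

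By Calabi's rigidity theorem \cite{Calabi}, two holomorphic immersions of a connected Riemann surface into $\mathbb{CP}^3$ that induce the same metric differ by a unitary transformation. Applying this on each component of $\tS$, we find that all bundles $L$ of degree $D$ furnished by Lemma~\ref{lem:bundle} are holomorphically isomorphic. This contradicts the last assertion of that lemma and completes the proof. \qed

\section{Comparison of Neumann and magnetic spectra}\label{sec:magnetic}

We prove parts (i) and (iii) of Theorem~\ref{thm:C} for an arbitrary quaternionic line bundle with connection. This includes the complex case. Write $\lambda_j=\lambda_j(M,\nabla)$, and let $W$ be the $\HH$-span of orthonormal eigensections $w_1,\dots,w_n$ associated with $\lambda_1,\dots,\lambda_n$.

\subsection{Individual eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(i)} and \textup{(ii)}]
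Apply Proposition~\ref{prop:orth} with $p=1$ and put $\Phi=h(s)/|s|$. This is the traceless part of $s^*s/|s|$, so Lemma~\ref{lem:pointwise} gives $|d\Phi|^2\leq2|\nabla s|^2$. Moreover, $|\Phi|^2=|s|^2/2$. The components of $\Phi$ are orthogonal to $\varphi_1,\dots,\varphi_{n-1}$. Therefore
\[
 \mu_n\int_M|\Phi|^2\dv\leq\int_M|d\Phi|^2\dv
 \leq2\lambda_n\int_M|s|^2\dv=4\lambda_n\int_M|\Phi|^2\dv .
\]

For sharpness, take any metric on $\Sph^2$ and a complex line bundle of degree $n-1$ with constant magnetic field. It has $n$ independent holomorphic sections, so $\lambda_n|M|\leq2\pi(n-1)$ by the Bochner--Kodaira identity. By Lemma~\ref{lem:gluing}, $\mu_n|M|$ can be arbitrarily close to $8\pi(n-1)$. This proves (i).

In (ii) the form $2A$ has periods in $2\pi\mathbb Z$, so there is an $\Sph^1$-valued function $F$ with $dF=2iFA$. For $s$ in the complex span of the first $n$ magnetic eigenfunctions, put $u_s=F^{-1}s^2/|s|$. Then $|u_s|=|s|$ and $|du_s|\leq2|ds-isA|$. The continuous map
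\[
 \Sph^{2n-1}\to\C^{n-1},\qquad s\longmapsto\Bigl(\int_Mu_s\varphi_j\dv\Bigr)_{j=1}^{n-1},
\]
is multiplied by $e^{2i\theta}$ when $s$ is multiplied by $e^{i\theta}$. It is therefore a section of $\mathcal O(2)^{\oplus(n-1)}$ over $\mathbb{CP}^{n-1}$. The Euler number of this bundle is $2^{n-1}$, so the section has a zero. The corresponding $u_s$ gives $\mu_n\leq4\lambda_n$.
\end{proof}

\subsection{Sums of eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(iii)}]
Put $w=(w_1,\dots,w_n)$ and $F=w^*w/|w|$. For a Hermitian $n\times n$ matrix $X$, the Cauchy--Schwarz inequality gives $|\langle F,X\rangle|\leq|wX|$ pointwise. Since the $w_a$ are orthonormal,
\[
 \int_M\langle F,X\rangle^2\dv\leq\int_M|wX|^2\dv=|X|^2 .
\]
By duality, the numbers $\beta_j=|\int_MF\varphi_j\dv|^2$ lie in $[0,1]$. Parseval's identity and Lemma~\ref{lem:pointwise} give
\[
 \sum_{j\geq1}\beta_j=\int_M|w|^2\dv=n,
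 \qquad
 \sum_{j\geq1}\beta_j\mu_j=\int_M|dF|^2\dv\leq2\sum_{j=1}^n\lambda_j .
\]
For weights in $[0,1]$ with sum $n$, one has $\sum_j\beta_j\mu_j\geq\mu_1+\dots+\mu_n$. This proves the first inequality. Taking $n=2k$ yields $k\mu_{k+1}\leq4k\lambda_{2k}$, which is the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $n\geq2$ and $D=2n-\chi$. Choose a nonzero $\rho\in C^\infty(\Sigma)$ supported in $\Omega$, with $0\leq\rho\leq1$. Apply Lemma~\ref{lem:bundle} with $B=b\rho$, where $b=\pi D/\int_\Sigma\rho\dv$. By \eqref{eq:Bochner}, every $s\in H^0(L)$ satisfies
\[
 \int_\Omega|\nabla s|^2\dv\leq b\int_\Omega|s|^2\dv .
\]
Hence $\lambda_n(\Omega,\nabla)\leq b$ by \eqref{eq:RR}, and the preceding proof gives $\mu_1+\dots+\mu_n\leq2nb$. Letting $\int_\Sigma\rho\dv\to|\Omega|$, we obtain
\[
 |\Omega|\sum_{j=1}^n\mu_j(\Omega)\leq2\pi n(2n-\chi).
\]
The choice $n=k+1$ gives \eqref{eq:sum}. The choice $n=2k$ gives \eqref{eq:linear}, because the sum is then at least $k\mu_{k+1}$.
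\end{proof}

\appendix
\section{Equivariant zeros and sharpness}

\subsection{The bordism class of a zero set}

We use the following classical facts. Here $\pi_j^s$ is the $j$th stable homotopy group of spheres.

\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.3em]
\item The Hopf fibration $\Sph^7\to\Sph^4$ represents a generator $\nu$ of $\pi_3^s=\mathbb Z/24$, and $\nu^2$ is the nonzero element of $\pi_6^s=\mathbb Z/2$ \cite{Toda}.

\item Let $F$ be a real vector bundle of rank $r$ over a closed manifold $G$ of dimension $r+d$. Let $\mathrm{Th}$ be the Thom spectrum of $F-TG$, shifted so that its bottom cell has dimension zero. It has one cell for each cell of $G$, of the same dimension. The zero set of a transverse section of $F$ is a closed $d$-manifold whose stable normal bundle is identified with the restriction of $F-TG$. By the Pontryagin--Thom construction it defines a class in $\pi_d(\mathrm{Th})$. Any two sections are homotopic, so this class does not depend on the section. In particular, it vanishes if $F$ has a nowhere zero section; see \cite{Koschorke}.

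\item The Thom spectrum of a stable bundle $\xi$ over $\Sph^4$ is $S^0\cup_\alpha e^4$, where $\alpha\in\pi_3^s$ is, up to sign, the image of $\xi$ under the $J$-homomorphism \cite[Section~10]{Adams}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:zero}}

The case $n=2$ is trivial. Let $n=4$. The quotient $V_2(\HH^4)/\Sp(2)$ is the Grassmannian $G=\Gr_2(\HH^4)$, a closed manifold of dimension $16$. Let $\mathsf E\to G$ be the bundle of rank five associated with $\cE$. Equivariant maps $V_2(\HH^4)\to\cE^2$ are sections of $F=\mathsf E\oplus\mathsf E$. It suffices to show that the class in $\pi_6(\mathrm{Th})$ described in (b) is nonzero.

\smallskip
\emph{Step 1: a section with one zero.} Denote the rows of $Z\in V_2(\HH^4)$ by $z_1,\dots,z_4\in\HH^{1\times2}$. Consider the equivariant map
\[
 Z\longmapsto\bigl(h(z_3),h(z_4)\bigr).
\]
The corresponding section vanishes only at the point $o\in G$ where $z_3=z_4=0$. Near $o$, each orbit has a unique representative whose first two rows form the positive matrix $(I-z_3^*z_3-z_4^*z_4)^{1/2}$. This gives coordinates $(z_3,z_4)$ on $G$ and a trivialization of $F$. In them the section is
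\[
 h\times h:\R^8\times\R^8\to\R^5\times\R^5 .
\]
The one-point compactification of $h$ is homotopic to the suspension of the Hopf fibration. Hence that of $h\times h$ represents $\nu^2$.

Perturb the section near $o$ by subtracting a small regular value of $h\times h$, multiplied by a cutoff function. The new zero set is the preimage of that value, with its natural framing, and it lies inside the chart. Our class is therefore the image of $\nu^2$ under the inclusion of the bottom cell,
\begin{equation}\label{eq:bottom}
 \pi_6^s\longrightarrow\pi_6(\mathrm{Th}).
\end{equation}

\emph{Step 2: the map \eqref{eq:bottom} is injective.} The Schubert cells of $G$ have dimensions divisible by four. The $7$-skeleton is a single sphere $\mathbb{HP}^1=\Sph^4$. Thus $\pi_6(\mathrm{Th})$ may be computed from the restriction of $F-TG$ to this sphere.

Over $\mathbb{HP}^1$ the tautological bundle of $G$ and its orthogonal complement are $\gamma\oplus\HH$ and $\gamma^\perp\oplus\HH$, where $\gamma$ is the tautological line bundle. As real bundles,
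\[
 TG|_{\mathbb{HP}^1}=\operatorname{Hom}_\HH(\gamma\oplus\HH,\gamma^\perp\oplus\HH)
 \cong T\Sph^4\oplus\gamma\oplus\gamma^\perp\oplus\R^4 .
\]
This bundle is stably trivial. So $F-TG$ restricts stably to twice the class of $\mathsf E$. By (c), the $7$-skeleton of $\mathrm{Th}$ is $S^0\cup_{2\beta}e^4$ for some $\beta\in\pi_3^s$. The exact sequence of this mapping cone reads
\[
 \pi_3^s\xrightarrow{\ 2\beta\ }\pi_6^s\longrightarrow\pi_6(S^0\cup_{2\beta}e^4)=\pi_6(\mathrm{Th}).
\]
The first arrow is zero because $\pi_6^s=\mathbb Z/2$. Hence \eqref{eq:bottom} is injective. Since $\nu^2\neq0$ by (a), the theorem holds for $n=4$.

\smallskip
\emph{Step 3: the case $n=3$.} Suppose that $\Theta:V_2(\HH^3)\to\cE$ is continuous, equivariant and nowhere zero. For $Z\in V_2(\HH^4)$ let $Z'$ consist of its first three rows. The matrix $Z'^*Z'=I-z_4^*z_4$ is invertible when $|z_4|<1$. Define
\[
 Z\longmapsto\Bigl((1-2|z_4|^2)_+\,\Theta\bigl(Z'(Z'^*Z')^{-1/2}\bigr),\ h(z_4)\Bigr),
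\]
where the first entry is zero if $|z_4|^2\geq1/2$. This map is continuous and equivariant. Its second entry vanishes only when $z_4=0$, and then its first entry does not. This contradicts the case $n=4$. \qed

\subsection{Degenerating metrics and sharpness}

The following is the usual connected-sum construction; compare \cite{CES}.

\begin{lemma}\label{lem:gluing}
If $k\geq1$ and $0\leq m\leq k$, then $\Lambda_k(N_m)\geq8\pi k+4\pi m$.
\end{lemma}

\begin{proof}
Take $m$ round projective planes of area $12\pi$ and $k-m$ round spheres of area $8\pi$. Each has first positive eigenvalue one. Their disjoint union has $k$ components, so its $(k+1)$st eigenvalue is one. Its area is $8\pi k+4\pi m$.

Eigenvalues and area are continuous under uniform convergence of metrics. At an arbitrarily small cost, we may therefore make each piece flat near two points. Remove disks of radius $\varepsilon$ around as many of these points as are needed to glue the pieces into a chain along the boundary circles. The result is $N_m$ with a continuous metric. Cutting along the circles enlarges the form domain. Hence its $(k+1)$st eigenvalue is at least the $(k+1)$st Neumann eigenvalue of the disjoint union of the perforated pieces. As $\varepsilon\to0$, the Neumann spectrum of each perforated piece converges to the spectrum of the closed piece \cite{RT}. A uniform approximation by smooth metrics completes the proof.
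\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $\mu_{k+1}\leq H_k$ and $2-\chi(N_m)=m$, Theorem~\ref{thm:A} gives $\Lambda_k(N_m)\leq8\pi k+4\pi m$. Lemma~\ref{lem:gluing} gives the reverse inequality. If $m\geq2$, then $\chi(N_m)\leq0$, so \eqref{eq:main} is strict for every smooth metric.
\end{proof}

\end{document}
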